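\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{informaltheorem}[theorem]{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\yes}{\textsc{Yes}}
\newcommand{\no}{\textsc{No}}

\title{Almost-Linear Time Algorithms for Length-Constrained Flows and Paths:\\
Static and Decremental Graphs via Random Clocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study flows in directed graphs in which \emph{every} flow path must have length at most $L$. We give a deterministic algorithm that decides, up to a factor $1+\eps$ in the flow value and in $L$, whether such a flow of prescribed value and cost exists. It keeps the answer current under edge deletions, capacity decreases, cost increases and length increases, in total time $m^{1+o(1)}\poly(1/\eps)$.

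We know of no earlier almost-linear bound even for a single path in a static graph. That case is the restricted shortest path problem, and for it we obtain a deterministic fully polynomial approximation scheme with running time $\Ot(m/\eps^2)$. The classical schemes take time $\Ot(mn/\eps)$. The faster randomized algorithms of Ashvinkumar, Bernstein and Karczmarz relax both criteria and take time $\Ot(\min\{n^2,mn^{3/5}\})$.

Both results measure length with a random clock that has only $\Ot(1/\eps^2)$ positions, however many edges a path has. The resulting linear program is not a flow problem. We show that its dual can nevertheless be optimized with ordinary min-ratio cuts.
\end{abstract}

\section{Introduction}

Minimum-cost flow can be solved in almost-linear time \cite{CKL22}, and its thresholded version can be maintained in the same total time under edge insertions \cite{CKL24} or edge deletions \cite{BCK24}. These algorithms control linear quantities, such as the average length of a flow path. They cannot limit the length of each individual path, as a deadline or a hop bound requires. With such a limit the problem is NP-hard \cite{GJ79,BEH10}, so we ask for a $(1+\eps)$-approximation.

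\begin{definition}\label{def:problem}
Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges, terminals $s\ne t$, and nonnegative integer lengths $\ell_e$ and costs $c_e$. The edges are partitioned into \emph{groups}, and group $\pi$ has a positive integer capacity $u_\pi$. (Ordinary capacities are the case of singleton groups.) An \emph{$L$-bounded flow} assigns nonnegative amounts to $s$-$t$ paths of length at most $L$, so that the edges of each group $\pi$ together carry at most $u_\pi$.

A \emph{decremental update} deletes an edge, lowers a capacity, or raises a cost or a length. In the \emph{thresholded length-constrained flow problem} with parameters $F,B,L,\eps$, an algorithm answers initially and after each decremental update. It may answer \no{} only if no $L$-bounded flow has value at least $F$ and cost at most $B$. It may answer \yes{} only if some $(1+\eps)L$-bounded flow has value at least $(1-\eps)F$ and cost at most $B$.
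\end{definition}

\begin{informaltheorem}
For polynomially bounded data, the thresholded length-constrained flow problem with $Q$ updates can be solved deterministically in total time $(m+Q)m^{o(1)}\poly(1/\eps)$.
\end{informaltheorem}

Theorem~\ref{thm:main} is the formal statement. The usual way to enforce a length bound is to round lengths and make one copy of the graph for each value of the length travelled so far. Rounding errors add up along a path, so this takes about $n/\eps$ copies. We instead let an edge advance an integer clock by a \emph{random} amount with the correct mean, drawn after the traveller has committed to the edge. The error then depends on the total length and not on the number of edges, and $\Ot(1/\eps^2)$ copies suffice.

For a single path, each copy can be processed by one run of Dijkstra's algorithm.

\begin{informaltheorem}
A path of length at most $L$ whose cost is within $1+\eps$ of the cheapest such path can be found deterministically in time $\Ot(m/\eps^2)$ in any directed graph.
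\end{informaltheorem}

For flows, the copies share capacities, and the flow on an edge must split between two copies in a fixed ratio. We solve the dual of this program with the min-ratio cut data structure of van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva \cite{BCK24}. Apart from one ordinary maximum flow computation, it is the only advanced tool we use.

\subsection{Comparison to Earlier Algorithms}

The single-path problem is known as \emph{restricted shortest path} (RSP). Hassin \cite{Has92} gave a fully polynomial approximation scheme (FPTAS) for it, and Lorenz and Raz \cite{LR01} reached time $O(mn(\log\log n+1/\eps))$. Goel et al.\ \cite{GRKL01} obtained $\Ot(mn/\eps)$ for the variant that relaxes the length and not the cost. For undirected graphs, Bernstein \cite{Ber12} gave a randomized $mn^{o(1)}$-time algorithm that relaxes both criteria, and asked whether $o(mn)$ is possible in directed graphs. Ashvinkumar, Bernstein and Karczmarz \cite{ABK25} answered this with randomized algorithms of time $\Ot(n^2)$ and $\Ot(mn^{3/5})$ for fixed $\eps$, again relaxing both criteria. These are the best earlier bounds that we know of. Our algorithm is near-linear at every density, is deterministic, and keeps one criterion exact.

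Approximation schemes for length-bounded flows use RSP as an oracle \cite{FS07,BEH10}. For integer lengths and a small bound $L$, Haeupler, Hershkowitz and Saranurak \cite{HHS23} achieve work $\Ot(m)\poly(L,1/\eps)$. Our running time does not grow with $L$ within the polynomial range. Ordinary min-cost flow and Markov's inequality give only a weak substitute: length $(1+\eps)L$ for an $\Omega(\eps)$ fraction of the flow.

\subsection{Applications}

\paragraph{Application \#1: Static and decremental length-constrained flow.}
Write $\chi=2^{O(\log^{5/6}m\log\log m)}$.

\begin{theorem}\label{thm:main}
Suppose that $L\ge1$ and all lengths, costs and capacities are integers bounded by $m^{O(1)}$, and that $F,B,\eps$ are quotients of positive integers bounded by $m^{O(1)}$. A deterministic algorithm solves the thresholded length-constrained flow problem over $Q$ updates in total time $(m+Q)\chi\,\eps^{-O(1)}$. After any \yes{}, it can output a representation of the promised flow in time $m\chi\,\eps^{-O(1)}$.
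\end{theorem}

The representation is a Markov chain of size $O(m\eps^{-2}\log(2/\eps))$ and a scalar. Each run of the chain is either discarded or yields a short $s$-$t$ path, and the flow on a path is the scalar times its probability. Taking $Q=0$ gives a static algorithm. The corollaries below make the same assumptions on the data.

\begin{corollary}\label{cor:value}
Let $\mathrm{val}_L$ be the largest value of an $L$-bounded flow of cost at most $B$. In total time $(m+Q)\chi\,\eps^{-O(1)}$ one can deterministically maintain a number between $(1-\eps)\mathrm{val}_L$ and $\mathrm{val}_{(1+\eps)L}$ under decremental updates.
\end{corollary}
\begin{proof}
If $\mathrm{val}_L$ is positive, it lies between $m^{-O(1)}$ and $m^{O(1)}$. Run Theorem~\ref{thm:main} for all $F$ in a grid of ratio at most $1+\eps$ covering this range. Report $(1-\eps)F$ for the largest $F$ answered \yes{}, or $0$ if there is none. Then rescale $\eps$.
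\end{proof}

\paragraph{Application \#2: Restricted shortest paths in near-linear time.}
Let $\OPT_L(v)$ be the least cost of a $v$-$t$ path of length at most $L$, or $\infty$ if there is none.

\begin{theorem}\label{thm:rsp}
Let costs and lengths be integers in $[0,W]$ with $W\ge1$, and let $1\le L\le nW$ be an integer. A deterministic algorithm using $O((m+n\log n)\eps^{-2}\log(nW))$ arithmetic operations on $O(\log(nW/\eps))$-bit numbers computes a value $\mathrm{est}(v)\le\OPT_L(v)$ for every vertex $v$. For any $v$ with $\mathrm{est}(v)<\infty$, it can then output a $v$-$t$ path of cost at most $\mathrm{est}(v)$ and length at most $(1+\eps)L$ in time $n\eps^{-2}\log^{O(1)}(nW/\eps)$.
\end{theorem}

\begin{corollary}[FPTAS]\label{cor:fptas}
If $\OPT_L(s)<\infty$, then an $s$-$t$ path of length at most $L$ and cost at most $(1+\eps)\OPT_L(s)$ can be found deterministically in time $(m+n)\eps^{-2}\log^{O(1)}(nW/\eps)$.
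\end{corollary}
\begin{proof}
Dijkstra's algorithm on the edges of cost zero settles the case $\OPT_L(s)=0$. Otherwise apply Theorem~\ref{thm:rsp} with cost and length exchanged, and with an integer guess $C$ as the bound. Call $C$ \emph{successful} if $\mathrm{est}(s)\le L$. Every $C\ge\OPT_L(s)$ is successful. A successful $C$ yields a path of length at most $L$ and cost at most $(1+\eps)C$.

Consider the guesses $C_0=1$ and $C_{j+1}=\min\{nW,\lfloor(1+\eps)C_j\rfloor+1\}$, ending with $nW$. Binary search finds a successful guess that is either $C_0$ or follows an unsuccessful one. This guess is at most $(1+\eps)\OPT_L(s)$. Rescale $\eps$.
\end{proof}

\paragraph{Application \#3: Decremental restricted distance.}
The next result adds a length bound to the decremental $s$-$t$ distance algorithm of \cite{BCK24}.

\begin{corollary}
For positive costs, one can deterministically maintain a number between $\OPT_{(1+\eps)L}(s)$ and $(1+\eps)\OPT_L(s)$ under decremental updates in total time $(m+Q)\chi\,\eps^{-O(1)}$.
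\end{corollary}
\begin{proof}
Use unit capacities, $F=1$, and a grid of budgets $B$ of ratio at most $1+\eps$. Every $B\ge\OPT_L(s)$ is answered \yes{}. A \yes{} implies, by averaging, a path of length at most $(1+\eps)L$ and cost at most $B/(1-\eps)$. Report the least such bound, or $\infty$ if there is none, and rescale $\eps$.
\end{proof}

\paragraph{Application \#4: Several commodities.}
Given $h\le m^{O(1)}$ terminal pairs, take $h$ disjoint copies of $G$ and group together the copies of each edge. Join the pair of the $i$-th copy to a new source and sink by edges of length and cost zero, whose capacity is the demand of that pair. Corollary~\ref{cor:value} then maintains the maximum total length-constrained multicommodity flow of a directed graph in time $h(m+Q)\chi\,\eps^{-O(1)}$.

\subsection{Related Work}

\paragraph{Partially dynamic flows and distances.}
The $\ell_1$ interior point method is due to \cite{CKL22}, and its use in dynamic graphs began with \cite{BLS23}. From \cite{BCK24} we take three ideas: dual solutions survive decremental updates, they can be improved along cuts, and a primal flow can be read off once no good cut remains. Almost-linear algorithms for approximate single-source distances were later found for incremental graphs \cite{Liu25} and for decremental graphs \cite{CLMW26}. They concern one weight function.

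\paragraph{Randomized discretization.}
Chen, Song and Sahni \cite{CSS08} round the lengths in RSP randomly and then solve the rounded instance. In their approach the optimizer sees the rounding errors before choosing a path, whereas our traveller does not. Interpolating a value function between grid points and reading the result as a controlled Markov chain is classical in numerical control \cite{KD01}. Kumar and Vladimirsky \cite{KV10} discretize a budget dimension for constrained control problems. We also use Knuth's observation that Dijkstra's algorithm tolerates more general edge functions \cite{Knu77}, and pessimistic estimators \cite{Rag88}.

\paragraph{Lower bounds and limitations.}
Exact RSP is NP-hard \cite{GJ79}, and Kociumaka and Polak \cite{KP23} give fine-grained evidence that Bellman--Ford is optimal for exact hop bounds. Theorem~\ref{thm:main} relaxes both the length and the value, so it does not subsume the exact threshold algorithm of \cite{BCK24}. Its exponent of $1/\eps$ is large and we have not optimized it. It also does not return a path in subpolynomial time after each update.

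\paragraph{Paper Organization.}
Section~\ref{sec:overview} is an overview, and Section~\ref{sec:prelim} states the data structure we use. Section~\ref{sec:clock} analyzes the clock and proves Theorem~\ref{thm:rsp}. Section~\ref{sec:lp} introduces the linear program, and Section~\ref{sec:ipm} solves it and proves Theorem~\ref{thm:main}.

\section{Overview}\label{sec:overview}

\subsection{Replacing Length by a Clock}

Scale lengths so that $L$ becomes $k\approx\eps^{-2}$, up to a logarithmic factor. An edge of scaled length $q+p$, with $q$ an integer and $p\in[0,1)$, advances the clock by $q+1$ with probability $p$ and by $q$ otherwise. The traveller pays a large penalty if the clock passes $K\approx(1+\eps)k$.

A fixed path of length at most $L$ is rarely penalized. Conversely, clock minus scaled length is a martingale whose variance is at most the scaled length. So even a traveller who watches the clock can rarely go much further than $L$ before it runs out. The optimal expected cost therefore approximates the restricted distance.

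\subsection{Solving the Dual via Min-Ratio Cuts}

The dual program for flows has a potential $y(v,i)$ for each vertex and clock position, and a price $w$ for each capacity. A typical constraint, for an edge from $v$ to $v'$, is
\[
y(v,i)\le c+w+(1-p)\,y(v',i)+p\,y(v',i+1).
\]
Its slack is a constant plus a positive combination of three potential differences, if we regard $w$ as the potential of an extra node. We give each difference its own edge in an auxiliary graph, and improve a barrier function along cuts of that graph.

This ignores cancellation among the three differences, so the algorithm may stop while better directions still exist. When it stops, we obtain an ordinary flow in the auxiliary graph whose splitting ratios are correct only up to $1\pm O(\rho)$, for a parameter $\rho$. Two facts make this harmless. First, slightly wrong ratios only make the clock run slightly slow or fast. Second, each unit of flow advances the clock at most $K+1$ times, so the error in the cost is $O(\rho K)$ regardless of the number of edges on its path. It is thus enough to take $\rho=\poly(\eps)$.

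\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We assume that $G$ has no self-loops or isolated vertices. We write $a=(1\pm\eta)b$ for $|a-b|\le\eta b$. For an arc $r$ and node potentials $y$, let $dy(r)=y(\mathrm{head}\,r)-y(\mathrm{tail}\,r)$. Given arc weights $b$, let $\|y\|_b=\sum_r b_r|dy(r)|$.

\paragraph{Min-ratio cuts.}
We use the following result as a black box.

\begin{theorem}[{\cite[Definition 5.2 and Theorem 5.4]{BCK24}}]\label{thm:ds}
Let $H$ be a connected multigraph with $O(N)$ arcs, weights $b_r\in[N^{-O(1)},N^{O(1)}]$, a polynomially bounded gradient $g\perp\one$, potentials $y$, and a threshold $\zeta>0$. For some $\gamma=2^{O(\log^{5/6}N\log\log N)}$, there is a deterministic data structure, initialized in time $\gamma N$, with the following properties.
\begin{enumerate}
\item In amortized time $\gamma$ it inserts or deletes an arc, adds a multiple of $\one_a-\one_{a'}$ to $g$, or returns $y(a)-y(a')$.
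\item It implicitly holds a node set $C$, and reports $g_C=\langle g,\one_C\rangle\le0$ and a number $b_C\ge\|\one_C\|_b$ with
\[
\frac{g_C}{b_C}\le\frac1\gamma\min_{\|\Delta\|_b>0}\frac{\langle g,\Delta\rangle}{\|\Delta\|_b}.
\]
\item For $0<\eta\le1/b_C$, a \emph{toggle} adds $\eta\one_C$ to $y$. It reports a set of arcs that includes every $r$ for which $b_r\,dy(r)$ has changed by at least $\zeta$ since $r$ was inserted or last reported. Any $T$ toggles report at most $\gamma T/\zeta$ arcs, and take amortized time $\gamma$ per toggle and per reported arc.
\end{enumerate}
\end{theorem}

The original statement has weights at least $1$. Multiplying $b$ and $g$ by a common factor and dividing $y$ by that factor gives the form above.

\section{Random Clocks}\label{sec:clock}

From now on $\eps\le1/10$, and we allow constant-factor losses in $\eps$. For an integer $k\ge1$ chosen later, set
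\[
K=\lfloor(1+\eps)k\rfloor,\qquad \beta=e^{-\eps^2k/3},\qquad [j]=\min\{j,K+1\}.
\]
For each edge let
\[
x_e=\min\{k\ell_e/L,\;K+1\},\qquad q_e=\lfloor x_e\rfloor,\qquad p_e=x_e-q_e .
\]
A \emph{tick of mean $x$} is a random variable that equals $\lfloor x\rfloor+1$ with probability $x-\lfloor x\rfloor$, and $\lfloor x\rfloor$ otherwise. Define
\[
Z(i,X)=\exp\bigl(-\eps i+(1-e^{-\eps})X\bigr).
\]

\begin{lemma}\label{lem:clock}
\begin{enumerate}
\item[(a)] A sum of independent ticks whose means add up to at most $k$ exceeds $K$ with probability at most $\beta$.
\item[(b)] If $T$ is a tick of mean $x$, then $\E\,Z(i+T,X+x)\le Z(i,X)$. Also $Z(i+1,X)\le Z(i,X)$.
\item[(c)] If $i\le K$ and $X>(1+3\eps)k$, then $Z(i,X)\ge1/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be a tick of mean $x=q+p$, where $q=\lfloor x\rfloor$. For every real $\theta$ we have $\theta\le e^\theta-1$, so
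\[
\E\,e^{\theta T}=e^{\theta q}\bigl(1+p(e^\theta-1)\bigr)\le\exp\bigl((e^\theta-1)x\bigr).
\]
With $\theta=\ln(1+\eps)$, Markov's inequality bounds the probability in (a) by $\exp(-k((1+\eps)\ln(1+\eps)-\eps))\le\beta$. Taking $\theta=-\eps$ gives (b). In (c), the exponent of $Z$ is at least
\[
k\bigl(-\eps(1+\eps)+(\eps-\eps^2/2)(1+3\eps)\bigr)=\tfrac32(1-\eps)\eps^2k\ge\eps^2k/3.\qedhere
\]
\end{proof}

\subsection{Restricted Shortest Paths}

\paragraph{The Algorithm.}
Let $M=nW$ and $k=\lceil3\eps^{-2}\ln(8M)\rceil$, so that $\beta M\le1/8$. We fill a table $h(v,i)$ for $i=K+1,K,\dots,0$. Set $h(v,K+1)=M$ for all $v$, and $h(t,i)=0$ for $i\le K$. For $v\ne t$ and $i\le K$, the entry $h(v,i)$ is to be the least of the following \emph{candidates}:
\begin{itemize}
\item the value $h(v,i+1)$, which we call \emph{waiting};
\item for each edge $e=(v,v')$, the value
\[
c_e+(1-p_e)\,h(v',[i+q_e])+p_e\,h(v',[i+q_e+1]),
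\]
rounded up to a multiple of $1/(8n)$.
\end{itemize}
Only edges with $q_e=0$ refer to layer $i$ itself. Initialize the labels of layer $i$ with all other candidates. Then repeatedly settle the unsettled vertex $v'$ of least label, and offer the candidates of the edges with $q_e=0$ that enter $v'$. Each vertex records the action that gave its final label.

We have $h(v',i)\le h(v',i+1)$, so a candidate offered by $v'$ is at least $h(v',i)$. Hence vertices are settled in nondecreasing order, and each final label is at most all of its candidates. A recorded edge with $q_e=0$ leads to a vertex that was settled earlier. With Fibonacci heaps \cite{FT87}, a layer takes $O(m+n\log n)$ operations.

Set $\mathrm{est}(v)=\lfloor h(v,0)+1/4\rfloor$ if $h(v,0)\le M-1/2$, and $\mathrm{est}(v)=\infty$ otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:rsp}]
The operation count follows from $K=O(\eps^{-2}\log(nW))$.

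\emph{The estimate is at most $\OPT_L(v)$.} Let $P$ be a simple $v$-$t$ path of length at most $L$ and cost $\OPT_L(v)\le M-1$. Follow $P$ from clock $0$ with independent ticks of means $x_e$, and stop at $t$ or when the clock exceeds $K$. In a step along $e$, the current table entry is at most $c_e+1/(8n)$ plus the expected next entry. The last entry is $M$ if the clock has exceeded $K$, and $0$ otherwise. By Lemma~\ref{lem:clock}(a),
\[
h(v,0)\le\OPT_L(v)+1/8+\beta M\le\OPT_L(v)+1/4 .
\]
So $\mathrm{est}(v)$ is finite and at most $\OPT_L(v)$.

\emph{Finding a path.} Suppose that $h(v,0)\le M-1/2$. We walk from $v$ with clock $0$, following the recorded actions. Let $v'$ be the current vertex and $i$ the clock. Let $A$ and $X$ be the sums of $c_e$ and of $x_e$ over the edges traversed. Put
\[
\Psi=A+h(v',[i])+\beta M\,Z(i,X).
\]
Initially $\Psi\le h(v,0)+1/8$. Waiting adds $1$ to the clock and does not increase $\Psi$. If the recorded action is an edge $e$, then a tick of mean $x_e$ does not increase $\Psi$ in expectation, by the definition of the table and Lemma~\ref{lem:clock}(b). We deterministically take the outcome with the smaller value of $\Psi$.

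We stop at $t$ or when $i>K$. Every step raises the clock or moves to a vertex settled earlier in the same layer, so there are at most $n(K+1)$ steps. It suffices to evaluate $\Psi$, capped at $M$, to within $1/(16n(K+1))$. Then throughout the walk
\[
\Psi\le h(v,0)+1/4<M .
\]
It follows that the clock never exceeds $K$, so the walk ends at $t$. In particular each of its edges has $x_e=k\ell_e/L$. Also $Z<1/\beta$ at the end, so the length is at most $(1+3\eps)L$ by Lemma~\ref{lem:clock}(c). The cost $A$ is an integer and at most $h(v,0)+1/4$, hence at most $\mathrm{est}(v)$. Removing cycles from the walk gives the path.
\end{proof}

\section{A Linear Program for Length-Constrained Flow}\label{sec:lp}

Divide all capacities by $F$ and multiply all costs by $\eps F/B$. The target is now a flow of value $1$ and cost at most $\eps$. Take $k=\lceil6\eps^{-2}\ln(1/\eps)\rceil$, so that $\beta\le\eps^2$. A deleted edge is kept with infinite length, that is, with $x_e=K+1$.

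\paragraph{The auxiliary graph.}
The graph $H$ has a \emph{root} $o$, a \emph{state} $(v,i)$ for each $v\in V$ and $0\le i\le K+1$, and a \emph{price node} for each group $\pi$. We normalize potentials by $y(o)=0$, and write $w_\pi$ for the potential of price node $\pi$. Each constraint $j$ has a constant $\kappa_j\ge0$ and owns at most three arcs $r$ of $H$, with \emph{shares} $a_r>0$. It requires that the slack
\[
s_j(y)=\kappa_j+\sum_{r\text{ owned by }j}a_r\,dy(r)
\]
be nonnegative. The following constraints own one arc each, of share $1$.

\begin{center}
\begin{tabular}{llll}
Name & Inequality & Arc & $\kappa_j$\\\hline
wait ($v\in V$, $i\le K$) & $y(v,i)\le y(v,i+1)$ & $(v,i)\to(v,i+1)$ & $0$\\
exit & $y(t,K)\le0$ & $(t,K)\to o$ & $0$\\
abandon ($v\in V$) & $y(v,K+1)\le1$ & $(v,K+1)\to o$ & $1$\\
enter ($v\in V$) & $y(v,0)\ge-1$ & $o\to(v,0)$ & $1$\\
price ($\pi$) & $w_\pi\ge0$ & $o\to\pi$ & $0$
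\end{tabular}
\end{center}

For each edge $e=(v,v')$, with group $\pi$, and each $i\le K$, there is also a \emph{move} constraint
\begin{equation}\label{eq:move}
y(v,i)\le c_e+w_\pi+(1-p_e)\,y(v',[i+q_e])+p_e\,y(v',[i+q_e+1]).
\end{equation}
It has $\kappa_j=c_e$ and owns the following arcs:
\begin{itemize}
\item a \emph{slow} arc $(v,i)\to(v',[i+q_e])$ of share $1-p_e$;
\item a \emph{fast} arc $(v,i)\to(v',[i+q_e+1])$ of share $p_e$, omitted if $p_e=0$;
\item a \emph{price} arc $o\to\pi$ of share $1$.
\end{itemize}
Let $N=O(mK)$ be the number of constraints, and let $j(r)$ be the owner of arc $r$. The objective, to be maximized, is the linear function
\[
D(y)=y(s,0)-\Omega(y),\qquad\text{where }\ \Omega(y)=\sum_\pi u_\pi w_\pi .
\]
We extend $D$ to all potentials by invariance under adding a constant. If $y$ is feasible, then $y(v,i)$ is nondecreasing in $i$ and lies in $[-1,1]$.

\paragraph{Parameters.}
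Let $U$ be the largest initial capacity after scaling, and set
\[
\delta=\frac{\eps^2}{100},\qquad \rho=\frac{\delta}{K+1},\qquad \mu=\frac{\delta}{N},\qquad \sigma=\frac{\mu}{U+1},\qquad \omega(x)=\frac1x+\frac{\sigma}{x^2}.
\]

\begin{definition}\label{def:balanced}
Let $y$ be strictly feasible, and put $z_j=\mu\,\omega(s_j(y))$. A vector $f$ on the arcs of $H$ is a \emph{balanced flow for $y$} if
\begin{enumerate}
\item[(i)] $\sum_r f_r\,d\Delta(r)=-D(\Delta)$ for all potentials $\Delta$, and
\item[(ii)] $f_r=(1\pm2\rho)\,a_r z_{j(r)}$ for every arc $r$.
\end{enumerate}
\end{definition}

Condition (i) says that $(s,0)$ has net outflow $1$, that flow is conserved at all other states, and that price node $\pi$ receives exactly $u_\pi$. The main result of this section gives a certificate for each answer.

\begin{theorem}\label{thm:cert}
\begin{enumerate}
\item If a feasible $y$ has $D(y)>\eps+\eps^2$, then no $L$-bounded flow has value at least $1$ and cost at most $\eps$.
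\item If a strictly feasible $y$ has $D(y)\le\eps+\eps^2+\delta$ and admits a balanced flow, then some $(1+4\eps)L$-bounded flow has value at least $1-4\eps$ and cost at most $\eps$.
\end{enumerate}
\end{theorem}

\subsection{Dual Certificates}

\begin{proof}[Proof of Theorem~\ref{thm:cert}(1)]
Let $P$ be an $s$-$t$ path of length at most $L$. Follow it from $(s,0)$ with independent ticks, and stop at its end or when the clock reaches $K+1$. By \eqref{eq:move}, the current potential plus the sum of $c_e+w_{\pi(e)}$ over the traversed edges is a submartingale. The final potential is at most $0$ if the clock is at most $K$, and is at most $1$ in any case. Lemma~\ref{lem:clock}(a) gives
\[
y(s,0)\le\sum_{e\in P}(c_e+w_{\pi(e)})+\eps^2 .
\]
Averaging over the paths of an $L$-bounded flow of value $1$ and cost at most $\eps$ would give $y(s,0)\le\eps+\Omega(y)+\eps^2$, a contradiction.
\end{proof}

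The next lemma explains why the dual suits decremental graphs.

\begin{lemma}\label{lem:mono}
If $y$ is feasible, then a decremental update decreases neither $D(y)$ nor any slack.
\end{lemma}
\begin{proof}
Lowering a capacity does not decrease $D$, because $w\ge0$. Raising a cost raises the slacks in \eqref{eq:move}. The last two terms of \eqref{eq:move} interpolate the nondecreasing sequence $y(v',[\,\cdot\,])$ linearly at the point $i+x_e$. So they do not decrease when $x_e$ grows, which covers length increases and deletions.
\end{proof}

\subsection{Extracting a Flow}

Fix $y$ and $f$ as in Theorem~\ref{thm:cert}(2). Let $\mathrm{cost}(f)$ charge $1$ per unit on enter and abandon arcs, and $c_e$ per unit on the slow and fast arcs of edge $e$.

\begin{lemma}\label{lem:cost}
$\mathrm{cost}(f)\le\eps+2\eps^2$.
\end{lemma}
\begin{proof}
Write $D=D(y)$ and $D_0=\eps+\eps^2+\delta$. Let
\[
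S=\sum_jz_js_j,\qquad \Lambda=\sum_jz_j\kappa_j,
\]
and let $\tau$ be the total flow on enter arcs. By (ii), $\tau\le\mathrm{cost}(f)\le(1+2\rho)\Lambda$. Note that $\rho\le\delta\le10^{-4}$. For a move $j$, write $p_j$ and $w_j$ for its probability and price.

\emph{Step 1: the flow on fast arcs is small.} No arc between states lowers the clock. So for each $i$, at most $1+\tau$ units of flow leave the set of states with clock at most $i$. A fast arc starting at clock $i\le K$ leaves this set. Hence
\begin{equation}\label{eq:fast}
\sum_{\text{moves }j}z_jp_j\le\tfrac54(K+1)(1+\tau).
\end{equation}
The price arcs entering $\pi$ carry at most $u_\pi$, so
\begin{equation}\label{eq:price}
\sum_{\text{moves }j}z_jw_j\le\tfrac54\,\Omega(y)\le\tfrac54(1-D).
\end{equation}

\emph{Step 2: $S$ is small.} By the argument of Step 1, every wait, exit, abandon or enter arc carries at most $1+\tau$. Every other constraint owns an arc of share $1$ that enters a price node, and this arc carries at most $U$. So $z_j\le2(U+1+\tau)$ for all $j$. Since $\sigma/x\le\frac12+\frac{\sigma^2}{2x^2}\le\frac12+\frac\sigma2\omega(x)$, we get
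\[
z_js_j=\mu\Bigl(1+\frac\sigma{s_j}\Bigr)\le\frac32\mu+\frac\sigma2z_j\le\mu\Bigl(\frac52+\tau\Bigr).
\]
Therefore $S\le\delta(\frac52+\tau)$.

\emph{Step 3: approximate complementary slackness.} Condition (i) with $\Delta=y$ gives
\[
S=\Lambda-D+\sum_r(a_rz_{j(r)}-f_r)\,dy(r).
\]
By (ii),
\begin{equation}\label{eq:cs}
\Lambda\le D+S+2\rho\sum_jz_j\sum_{r\text{ owned by }j}a_r|dy(r)|.
\end{equation}
For a constraint with one arc, the inner sum is at most $s_j+\kappa_j$. For a move, let $\xi$ be the value of $dy$ on its slow arc. Let $\nu\in[0,2]$ be the difference $y(v',[i+q_e+1])-y(v',[i+q_e])$. Then $s_j=\kappa_j+w_j+\xi+p_j\nu$, so the inner sum is at most
\[
|\xi|+p_j\nu+w_j\le s_j+\kappa_j+2w_j+4p_j .
\]
Substituting \eqref{eq:fast} and \eqref{eq:price} into \eqref{eq:cs} yields
\[
\Lambda\le D+5\rho(1-D)+(1+2\rho)S+2\rho\Lambda+10\delta(1+\tau).
\]
We have $D+5\rho(1-D)\le D_0+5\delta$. Also $(1+2\rho)S\le\delta(3+1.2\tau)$ and $\tau\le1.2\Lambda$. Thus $\Lambda\le D_0+18\delta+16\delta\Lambda$, and
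\[
\mathrm{cost}(f)\le\frac{1+2\delta}{1-16\delta}(D_0+18\delta)\le D_0+38\delta\le\eps+2\eps^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}(2)]
Consider the Markov chain that starts at $(s,0)$, leaves each state along an arc chosen with probability proportional to $f$, and stops at the root. All arcs carry positive flow and every state reaches the root, so the chain stops with probability one.

The conservation equations of an absorbing chain have a unique solution. So on arcs leaving states, $f$ is the expected traffic when one unit is injected at $(s,0)$ and further units are injected along the enter arcs. A run from $(s,0)$ alone therefore traverses each such arc $r$ at most $f_r$ times in expectation.

\emph{Most runs reach the exit.} By Lemma~\ref{lem:cost}, a run ends on an abandon arc with probability at most $\eps+2\eps^2$. Any other run takes the exit arc, so its clock never exceeds $K$. Such a run traces an $s$-$t$ walk in $G$ on edges with $x_e\le K$. These edges have not been deleted and satisfy $x_e=k\ell_e/L$.

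\emph{Most of these walks are short.} View a step of the chain as first choosing a constraint, and then, for a move, choosing its slow or fast arc. By (ii), the fast arc has conditional probability
\[
p'\ge\frac{1-2\rho}{1+2\rho}\,p_e\ge(1-4\rho)p_e .
\]
Before truncation at $K+1$, the clock thus advances by a tick of mean $q_e+p'\ge(1-4\rho)x_e$. Let $X$ be the sum of these means so far, and let $i$ be the untruncated clock. By Lemma~\ref{lem:clock}(b), $Z(i,X)$ is a nonnegative supermartingale that starts at $1$. Its final value is at least $1/\beta$ with probability at most $\beta\le\eps^2$.

A run that exits with length more than $(1+4\eps)L$ has $X>(1-4\rho)(1+4\eps)k\ge(1+3\eps)k$. By Lemma~\ref{lem:clock}(c), such runs have probability at most $\eps^2$.

\emph{The flow.} Discard abandoned runs and runs longer than $(1+4\eps)L$, and remove cycles from the others. Give each resulting path its probability as flow. The value is at least $1-\eps-3\eps^2$, and the cost is at most $\eps(1+2\eps)$ by Lemma~\ref{lem:cost}. By (ii), the slow and fast arcs of a move together carry at most $\frac{1+2\rho}{1-2\rho}\le1+2\eps$ times the flow on its price arc. So group $\pi$ carries at most $(1+2\eps)u_\pi$. Dividing the flow by $1+2\eps$ restores the capacities and the budget, and leaves value at least $1-4\eps$.
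\end{proof}

\section{An $\ell_1$-IPM on the Clocked Dual}\label{sec:ipm}

Let $\varphi(x)=\sigma/x-\ln x$, so that $\varphi'=-\omega$. On strictly feasible points we minimize
\[
\Phi(y)=-\frac{D(y)}\mu+\sum_j\varphi(s_j(y)).
\]
The parameter $\mu$ stays fixed. Since $\varphi$ is decreasing, Lemma~\ref{lem:mono} shows that updates never increase $\Phi$.

\paragraph{The Algorithm.}
Let $\gamma$ be as in Theorem~\ref{thm:ds} and put $\zeta=\rho/(26\gamma)$. Start from
\[
y(v,i)=-1+\frac{i+1}{K+3},\qquad w_\pi=\sigma .
\]
For each constraint $j$ we store its slack $\tilde s_j$ at the time of its last refresh, and a number $\tilde\omega_j=(1\pm\zeta)\,\omega(\tilde s_j)$. We run the data structure of Theorem~\ref{thm:ds} on $H$ with threshold $\zeta$, weights $b_r=a_r\tilde\omega_{j(r)}$, and the gradient $g$ defined by
\begin{equation}\label{eq:grad}
\langle g,\Delta\rangle=-\frac{D(\Delta)}\mu-\sum_rb_r\,d\Delta(r).
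\end{equation}

To \emph{refresh} $j$, we read its slack, recompute $\tilde\omega_j$, insert new copies of its arcs, delete the old copies, and correct $g$. This takes $O(1)$ operations and keeps $H$ connected. An update to an edge refreshes its $K+1$ moves. An update to a capacity is one change to $g$. After every $N$ operations we refresh all constraints by building a new copy of the data structure, which does not affect the amortized bounds.

Initially, and after each update, we do the following.
\begin{enumerate}
\item While $g_C/b_C\le-\rho/\gamma$, toggle with some $\eta\in[\zeta/(2b_C),\,\zeta/b_C]$, and refresh the owners of all reported arcs.
\item Compute $\tilde D=y(s,0)-(1+5\zeta)\sum_\pi u_\pi\tilde w_\pi$, where $\tilde w_\pi$ is the stored slack of the price constraint of $\pi$. The sum is maintained under refreshes and capacity updates. Answer \no{} if $\tilde D>\eps+\eps^2$, and \yes{} otherwise.
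\end{enumerate}

\subsection{Analysis}

\begin{lemma}[Range]\label{lem:range}
The initial point is strictly feasible. Let $\Phi_0$ be its potential. At any time, every strictly feasible $y$ with $\Phi(y)\le\Phi_0$ satisfies $\Phi_0-\Phi(y)=O(N\delta^{-1}\log m)$, and all its slacks lie in $[m^{-O(1)},m^{O(1)}]$.
\end{lemma}
\begin{proof}
All initial slacks are at least $\sigma$, and the initial objective is at least $-2$. So $\Phi_0\le2/\mu+N(1+\ln(1/\sigma))$.

Let $R=m^{O(1)}$ bound all scaled costs and all values $1/u_\pi$ throughout the updates. For feasible $y$ and $\Omega=\Omega(y)$, every price is at most $R\Omega$, so every slack is at most $(R+2)(1+\Omega)$. Using $\ln(1+\Omega)\le\Omega$, $D\le1-\Omega$ and $N\le1/(2\mu)$, we get
\[
\Phi(y)\ge-\frac1\mu-N\ln(R+2)+\frac{\Omega}{2\mu}+\sum_j\frac\sigma{s_j}.
\]
This bounds $\Phi_0-\Phi(y)$. It also bounds $\Omega$ and each $\sigma/s_j$ by $m^{O(1)}$.
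\end{proof}

\begin{lemma}[Progress]\label{lem:progress}
At all times $s_j=(1\pm5\zeta)\tilde s_j$ and $\omega(s_j)=(1\pm13\zeta)\tilde\omega_j$. Each toggle decreases $\Phi$ by at least $\zeta\rho/(4\gamma)$.
\end{lemma}
\begin{proof}
Before a toggle, $b_r\,dy(r)$ has changed by less than $\zeta$ on each arc of $j$ since $j$ was refreshed. So $\tilde\omega_j|s_j-\tilde s_j|\le3\zeta$. The toggle has $\|\eta\one_C\|_b\le\zeta$. Hence $\tilde\omega_j|s_j-\tilde s_j|\le4\zeta$ on the whole segment from $y$ to $y+\eta\one_C$.

Since $\tilde\omega_j\ge(1-\zeta)/\tilde s_j$, the first claim follows, and the point stays strictly feasible. The second claim follows from the form of $\omega$, as $\zeta\le1/100$.

By \eqref{eq:grad}, the derivative of $\Phi$ in direction $\one_C$ anywhere on the segment is at most
\[
g_C+13\zeta\|\one_C\|_b\le-b_C\Bigl(\frac\rho\gamma-13\zeta\Bigr)=-\frac{\rho\,b_C}{2\gamma}.
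\]
Multiply by $\eta\ge\zeta/(2b_C)$.
\end{proof}

\begin{lemma}[Stopping]\label{lem:stop}
When the loop in step 1 ends, $y$ admits a balanced flow, and one maximum flow computation on $H$ finds it.
\end{lemma}
\begin{proof}
We have $g_C/b_C>-\rho/\gamma$. Theorem~\ref{thm:ds}(2), applied to $\Delta$ and to $-\Delta$, gives $|\langle g,\Delta\rangle|\le\rho\|\Delta\|_b$ for all $\Delta$. In particular this holds for every cut. By the max-flow min-cut theorem there is a vector $\xi$ with $|\xi_r|\le\rho b_r$ and
\[
\langle g,\Delta\rangle=\sum_r\xi_r\,d\Delta(r)\quad\text{for all }\Delta .
\]
Put $f_r=\mu(b_r+\xi_r)$. Then \eqref{eq:grad} gives condition (i) of Definition~\ref{def:balanced}. Lemma~\ref{lem:progress} and $13\zeta\le\rho/2$ give condition (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm with accuracy $\min\{\eps/4,1/10\}$, which we again call $\eps$.

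\emph{Correctness.} By Lemma~\ref{lem:progress},
\[
\tilde D\le D(y)\le\tilde D+11\zeta\,\Omega(y).
\]
So a \no{} is justified by Theorem~\ref{thm:cert}(1). Suppose the answer is \yes{}. If $D(y)>0$, then $\Omega(y)\le1$. In either case $D(y)\le\eps+\eps^2+\delta$, because $11\zeta\le\delta$. Lemma~\ref{lem:stop} and Theorem~\ref{thm:cert}(2) then justify the answer.

\emph{Precision.} Neither toggles nor updates increase $\Phi$, so Lemma~\ref{lem:range} applies throughout. Each positive share is at least $1/L$. So the weights and the gradient lie in the range required by Theorem~\ref{thm:ds}. At a toggle, $b_C\le\gamma|g_C|/\rho=m^{O(1)}$. We can therefore choose all $\tilde\omega_j$ and $\eta$ as integer multiples of one number $m^{-O(1)}$. The slacks, weights and gradients are then rationals with a common denominator of size $m^{O(1)}$.

\emph{Running time.} By Lemmas~\ref{lem:range} and \ref{lem:progress}, the total number of toggles over all updates is
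\[
T=O\bigl(\gamma^2N\rho^{-2}\delta^{-1}\log m\bigr).
\]
They cause at most $\gamma T/\zeta$ refreshes, and the updates cause $O(QK)$ more. Each refresh takes amortized time $O(\gamma)$. Now $N=O(mK)\le m^{O(1)}$, and $K$, $1/\delta$ and $1/\rho$ are all $\eps^{-O(1)}$. The total time is therefore $(m+Q)\chi\,\eps^{-O(1)}$.

\emph{Output.} After a \yes{}, compute the balanced flow of Lemma~\ref{lem:stop} with the deterministic static algorithm of \cite{BCK24}, in time $N\chi$. It defines the Markov chain in the proof of Theorem~\ref{thm:cert}(2), and the scalar is $F/(1+2\eps)$.
\end{proof}

\begin{thebibliography}{CLMW26}\small

\bibitem[ABK25]{ABK25} V. Ashvinkumar, A. Bernstein, and A. Karczmarz. Faster approximation algorithms for restricted shortest paths in directed graphs. SODA 2025.

\bibitem[BEH+10]{BEH10} G. Baier, T. Erlebach, A. Hall, E. K\"ohler, P. Kolman, O. Pangr\'ac, H. Schilling, and M. Skutella. Length-bounded cuts and flows. \emph{ACM Trans. Algorithms}, 2010.

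\bibitem[Ber12]{Ber12} A. Bernstein. Near linear time $(1+\eps)$-approximation for restricted shortest paths in undirected graphs. SODA 2012.

\bibitem[BCK+24]{BCK24} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, and S. Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow and more via duality. FOCS 2024. arXiv:2407.10830.

\bibitem[BLS23]{BLS23} J. van den Brand, Y. P. Liu, and A. Sidford. Dynamic maxflow via dynamic interior point methods. STOC 2023.

\bibitem[CKL+22]{CKL22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

\bibitem[CKL+24]{CKL24} L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, and M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. STOC 2024.

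\bibitem[CSS08]{CSS08} S. Chen, M. Song, and S. Sahni. Two techniques for fast computation of constrained shortest paths. \emph{IEEE/ACM Trans. Networking}, 2008.

\bibitem[CLMW26]{CLMW26} B. Cui, H. Li, X. Miao, and H. Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.

\bibitem[FS07]{FS07} L. Fleischer and M. Skutella. Quickest flows over time. \emph{SIAM J. Comput.}, 2007.

\bibitem[FT87]{FT87} M. L. Fredman and R. E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{J. ACM}, 1987.

\bibitem[GJ79]{GJ79} M. R. Garey and D. S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem[GRKL01]{GRKL01} A. Goel, K. G. Ramakrishnan, D. Kataria, and D. Logothetis. Efficient computation of delay-sensitive routes from one source to all destinations. INFOCOM 2001.

\bibitem[HHS23]{HHS23} B. Haeupler, D. E. Hershkowitz, and T. Saranurak. Maximum length-constrained flows and disjoint paths: Distributed, deterministic, and fast. STOC 2023.

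\bibitem[Has92]{Has92} R. Hassin. Approximation schemes for the restricted shortest path problem. \emph{Math. Oper. Res.}, 1992.

\bibitem[Knu77]{Knu77} D. E. Knuth. A generalization of Dijkstra's algorithm. \emph{Inf. Process. Lett.}, 1977.

\bibitem[KP23]{KP23} T. Kociumaka and A. Polak. Bellman--Ford is optimal for shortest hop-bounded paths. ESA 2023.

\bibitem[KV10]{KV10} A. Kumar and A. Vladimirsky. An efficient method for multiobjective optimal control and optimal control subject to integral constraints. \emph{J. Comput. Math.}, 2010.

\bibitem[KD01]{KD01} H. J. Kushner and P. Dupuis. \emph{Numerical Methods for Stochastic Control Problems in Continuous Time}. Springer, 2001.

\bibitem[Liu25]{Liu25} Y. P. Liu. Incremental shortest paths in almost linear time via a modified interior point method. arXiv:2506.19207, 2025.

\bibitem[LR01]{LR01} D. H. Lorenz and D. Raz. A simple efficient approximation scheme for the restricted shortest path problem. \emph{Oper. Res. Lett.}, 2001.

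\bibitem[Rag88]{Rag88} P. Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. \emph{J. Comput. Syst. Sci.}, 1988.

\end{thebibliography}

\end{document}
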